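\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,booktabs}
\usepackage[margin=2cm]{geometry}

\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{theorem*}{Theorem}
\newtheorem*{maintheorem*}{Main Theorem}
\newtheorem*{criterion*}{Criterion}
\newtheorem*{corollaryA*}{Corollary A}
\newtheorem*{corollaryB*}{Corollary B}
\theoremstyle{definition}
\newtheorem*{example*}{Example}
\theoremstyle{remark}
\newtheorem*{remark*}{Remark}
\numberwithin{equation}{section}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\dlog}{d\log}

\title{On K-stability of Fano 3-fold weighted hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
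\thanks{We work over $\CC$.}

\begin{document}

\begin{abstract}
We solve the Calabi problem for quasi-smooth terminal Fano 3-fold hypersurfaces in weighted projective spaces, by finding all K-polystable members of their $130$ families. We also give a numerical criterion for K-stability of weighted hypersurfaces of any dimension.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $X=X_d\subset\PP(a_0,\dots,a_n)$ be a well-formed quasi-smooth hypersurface $\{f=0\}$ of degree $d$ that is not a linear cone, where $n\geqslant 3$ and $a_0\leqslant\dots\leqslant a_n$. Suppose that its index
$$
I=a_0+\dots+a_n-d
$$
is positive, so that $X$ is a Fano variety. For $n=4$, the hypersurfaces with terminal singularities form $130$ families. The first $95$ have index $1$ and were found by Reid and Iano-Fletcher \cite{IF,CCC}. The other $35$ have index at least $2$, see \cite{BS}. We number the families as in \cite{ACP}.

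The Calabi problem asks which of these 3-folds carry a K\"ahler--Einstein metric or, equivalently \cite{LXZ}, which of them are K-polystable. In index $1$, it was studied by Cheltsov \cite{Ch}, by Kim, Okada and Won \cite{KOW}, and by Sano and Tasin \cite{ST2}. Campo and Okada completed this case.

\begin{theorem*}[\cite{CO}]
Every quasi-smooth terminal Fano 3-fold hypersurface of index $1$ is K-stable.
\end{theorem*}

Much less is known in higher index. The smooth hypersurfaces of index $2$ are K-stable \cite{AZ2,De,LX}, and there are results on Fermat and general members when all weights divide the degree \cite{LST,ST1}. In the opposite direction, the Lichnerowicz obstruction \cite{GMSY} says that a K\"ahler--Einstein member must satisfy $I<4a_0$. This kind of bound is not sufficient in general, as examples of surfaces \cite{KW} and of hypersurfaces of large dimension \cite{CFST} show. For recent work on surfaces of arbitrary index, see \cite{dP}.

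We treat all members of all families. One family needs separate notation. Every member $X_{15}\subset\PP(1,2,3,5,7)$ of Family 109 can be given, in coordinates $x,y,z,t,w$, by
\begin{equation}\label{eq:109}
w^2x+w\big(\alpha zt+\beta yz^2+\gamma y^4\big)+f_{15}(x,y,z,t)=0.
\end{equation}
Indeed, quasi-smoothness forces the monomials $w^2x$, $t^3$ and $z^5$ to occur, and a shift of $w$ removes the other monomials divisible by $wx$.

\begin{maintheorem*}
Let $X$ be a quasi-smooth terminal Fano 3-fold hypersurface. Then $X$ is K-polystable if and only if $I<4a_0$, with the following exceptions, which are K-unstable:
\begin{itemize}
\item $X_3\subset\PP(1,1,1,1,2)$;
\item $X_{15}\subset\PP(1,2,3,5,7)$ given by \eqref{eq:109} with $\alpha=\beta\gamma=0$.
\end{itemize}
Every K-polystable $X$ is K-stable, except for the quadric and for $X_4\subset\PP(1,1,1,2,2)$.
\end{maintheorem*}

\begin{corollaryA*}
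All quasi-smooth members of Families 1--103, 107, 108, 110 and 122 are K-stable.
\end{corollaryA*}

\begin{corollaryB*}
Exactly $110$ of the $130$ families have a quasi-smooth K\"ahler--Einstein member. Family 109 is the only one in which the existence of such a metric depends on the member.
\end{corollaryB*}

\begin{example*}
The hypersurface
$$
\big\{w^2x+\alpha wzt+t^3+z^5+y^6z+x^{15}=0\big\}\subset\PP(1,2,3,5,7)
$$
is quasi-smooth for $\alpha=0$, and hence for small $\alpha$. It is K-unstable for $\alpha=0$, and it is K-stable for small $\alpha\ne 0$.
\end{example*}

Most of Main Theorem follows from a result that holds in every dimension. Set
$$
\mu=\frac{I}{n},\qquad \partial_i=\frac{\partial}{\partial x_i}.
$$
For a point $P\in X$, let $r_P$ be the greatest common divisor of the weights of its non-zero coordinates. We call $P$ \emph{heavy} if there is an index $i$ such that
$$
\partial_if(P)\neq 0\qquad\text{and}\qquad (d-a_i)\Big(1-\frac{\mu}{a_i}\Big)\leqslant r_P-\mu.
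$$

\begin{criterion*}
Suppose that $X$ has no heavy points, $\mu<a_0$, and
$$
\mu\Big(\frac1{a_0}+\frac1{a_1}-\frac1d\Big)<1.
$$
Then $X$ is K-stable.
\end{criterion*}

Here is the idea. If $X$ is not K-stable, we take an optimal degeneration of the \emph{ambient} pair $(\PP,cX)$ for a suitable $c$. The derivations $\partial_i$ degenerate to additive group actions on the central fiber. Optimality forces these actions to move the limit of $f$, and the last inequality forces those of extreme weight to have the same orbits. Stretching a divisorial valuation along these orbits then contradicts optimality, unless the center of the degeneration contains a heavy point. For the remaining points, we use the Abban--Zhuang method \cite{AZ}.

\begin{remark*}
The optimal degeneration comes from \cite{LXZ}. Lemma~\ref{lem:variation} is a variant of the fact that such degenerations preserve stability thresholds \cite{BLZ,LWX}. Initial forms of locally nilpotent derivations are a standard tool of Kaliman and Makar-Limanov \cite{KML}. Heavy points are where the unstable examples of \cite{CFST,KW} are destabilized. For smooth hypersurfaces in $\PP^n$, the Criterion gives a part of the range recently obtained by K.~Liu and H.~Xu \cite{LiuXu}.
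\end{remark*}

\section{K-stability and valuations on cones}

\subsection{Expected vanishing orders}
By a \emph{cone} we mean a finitely generated graded domain $B=\bigoplus_{l\geqslant0} B_l$ with $B_0=\CC$. A real valuation $u$ of its fraction field is \emph{homogeneous} if $u(\sum g_l)=\min u(g_l)$ for $g_l\in B_l$. We allow negative values. For a homogeneous valuation, or for a linearly bounded multiplicative filtration, we set
$$
S(u)=\lim_{l\to\infty}\frac{\dim B}{l\dim B_l}\,\max\sum_i u(g_i).
$$
Here $\dim B$ is the Krull dimension, $l$ is sufficiently divisible, and the maximum is over all bases $\{g_i\}$ of $B_l$. It is attained on the bases adapted to $u$. We call
$$
\Delta=\frac{\dim B}{l\dim B_l}\sum_i\{g_i=0\}
$$
a \emph{basis type divisor} on $\Spec B$. We use the following facts, see \cite[\S2--3]{BJ} and \cite[\S2--3]{AZ}.
\begin{itemize}
\item Any two filtrations of $B_l$ have a common adapted basis.
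\item One has $u(\Delta)\leqslant(1+o(1))S(u)$ as $l\to\infty$, uniformly in $\Delta$ and in $u\geqslant0$.
\item The $S$-invariant of the filtration generated by $u|_{B_l}$ tends to $S(u)$ as $l\to\infty$.
\item If $u\geqslant 0$ on $B$ and $g$ is homogeneous of positive degree, then $S(u)\geqslant u(g)/\deg g$.
\end{itemize}

Let $R=\CC[x_0,\dots,x_n]$ and $\PP=\operatorname{Proj}R$. Valuations on $\PP$ and on $X$ correspond to homogeneous valuations on $R$ and on $R/(f)$ such that
$$
m(u):=\min_i\frac{u(x_i)}{a_i}=0.
$$
By well-formedness, this correspondence preserves the log discrepancy $A$. Our $S$ is $\dim B$ times the usual expected vanishing order of $\mathcal O(1)$. Thus, by \cite{Fu,Li,LXZ}, the variety $X$ is K-semistable (respectively, K-stable) if and only if
$$
\beta_X(u):=A(u)-\mu S(u)
$$
is non-negative (respectively, positive) for every divisorial valuation $u$ on $X$.

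\begin{theorem}[{\cite[Theorems 1.1 and 1.2]{LXZ}}]\label{thm:LXZ}
Suppose that a log Fano pair of dimension $N$ has stability threshold $\delta<\frac{N+1}{N}$. Then $\delta$ is computed by a divisorial valuation whose associated graded ring is finitely generated.
\end{theorem}

This is stated in \cite{LXZ} for a Veronese subring. The full graded ring is a domain that is integral over this subring, with a finite extension of fraction fields. So it is finitely generated as well.

\subsection{Log discrepancies and derivations}\label{sec:forms}
Let $u$ be an Abhyankar valuation of a function field $K$ of transcendence degree $N$. We call $y_1,\dots,y_N\in K^*$ a \emph{$u$-basis} if their initial forms in $\gr_uK$ are algebraically independent. For a non-zero derivation $\xi$ and a non-zero top form $\omega=g\,\dlog y_1\wedge\dots\wedge\dlog y_N$, we set
$$
o(\xi;u)=\inf_{h\in K^*}u\Big(\frac{\xi h}{h}\Big),\qquad A(\omega;u)=u(g).
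$$
The derivations $y_j\partial/\partial y_j$ do not decrease $u$. Hence $o(\xi;u)=\min_j u(\xi y_j/y_j)$. The number $A(\omega;u)$, and the form $\bar\omega$ obtained by replacing $g$ and the $y_j$ with their initial forms, do not depend on the $u$-basis.

These facts are standard, cf.~\cite{Te}. They are clear for coordinates on a smooth model in which $u$ is monomial. For any other $u$-basis, the logarithmic Jacobian matrix has entries of non-negative value, and its determinant has value $0$ by the Jacobian criterion. If $\omega$ generates the canonical sheaf at the center of $u$, then $A(\omega;u)$ is the usual log discrepancy. On $R$ we use $\Omega=dx_0\wedge\dots\wedge dx_n$, on $R/(f)$ we use its residue, and we simply write $A(u)$.

\begin{lemma}\label{lem:monomial}
Give the variables rational weights $u_0,\dots,u_n$. Let $f_u$ be the part of $f$ of least weight, and let $u_f$ be that weight. If $f_u$ is irreducible, then the weights define a valuation $u$ on $R/(f)$ with graded ring $R/(f_u)$, and
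$$
A(u)=\sum u_i-u_f,\qquad S(u)=\sum\frac{u_i}{a_i}-\frac{u_f}{d}.
$$
\end{lemma}

\begin{proof}
The weight filtration has the graded ring $R/(f_u)$, which is a domain. The formula for $S$ follows from its bigraded Hilbert series. If $\partial_jf_u\neq0$, then the $x_i$ with $i\ne j$ form a $u$-basis, which gives the formula for $A$.
\end{proof}

Adding a multiple of the degree to $u$ does not change $\beta_X(u)$. So there is no need to normalize $u$ when we compute this number.

The next lemma stretches a valuation along the orbits of an additive group.

\begin{lemma}\label{lem:stretch}
Let $\xi$ be a non-zero locally nilpotent derivation of an affine domain $B$ that preserves a rational top form $\omega$. Let $u$ be an Abhyankar valuation, and let $r>o(\xi;u)$. Then
$$
u'(g)=\min_{j\geqslant0}\big(u(\xi^jg)-jr\big),\qquad g\in B,
$$
is an Abhyankar valuation, and $A(\omega;u')=A(\omega;u)-r+o(\xi;u)$.
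\end{lemma}

\begin{proof}
Let $K$ be the fraction field of $B$, and let $\tilde u$ be the Gauss extension of $u$ to $K(T)$ with $\tilde u(T)=-r$. Let $\iota=\exp(T\xi)\colon K\to K(T)$. Then $u'=\tilde u\circ\iota$, so $u'$ is an Abhyankar valuation.

The derivation $\partial=\partial/\partial T-\xi$ kills $\iota(K)$, and $\partial T=1$. Moreover, $\iota(\omega)\wedge dT=\omega\wedge dT$. Take the image under $\iota$ of a $u'$-basis, and complete it to a $\tilde u$-basis by an element $z$. Computing in this basis, we get
$$
A(\omega\wedge dT;\tilde u)=A(\omega;u')-\tilde u(\partial z/z)=A(\omega;u')-o(\partial;\tilde u).
$$
Now compute in a $u$-basis completed by $T$. This gives $A(\omega\wedge dT;\tilde u)=A(\omega;u)-r$ and $o(\partial;\tilde u)=\min\{r,o(\xi;u)\}=o(\xi;u)$.
\end{proof}

\subsection{Abban--Zhuang method}\label{sec:AZ}
We need the method of \cite{AZ} in the language of cones. Let $B$ be a cone with an action of a torus $\mathbb T$ that contains the grading, and let $q$ be a smooth point of $\Spec B$. Set
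$$
\lambda_q(B)=\inf_u\frac{A(u)}{S(u)},
$$
where $u$ runs over the $\mathbb T$-invariant divisorial valuations whose center contains $q$. If $B=R/(f)$, $\mathbb T=\mathbb G_m$ and $q$ lies over $P\in X$, we write $\lambda_P(X)$. So $\lambda_P(X)=\mu\,\delta_P(X)$. We also use the multiplicity
$$
e(B)=\lim_{s\to1}(1-s)^{\dim B}\sum_l s^l\dim B_l,
$$
and we write $e(D)$ for the multiplicity of the coordinate ring of an invariant subvariety $D$.

Let $y_1,\dots,y_k\in B$ be $\mathbb T$-eigenvectors that form a part of a regular system of parameters at $q$. Let $u$ be a monomial valuation in them with positive integer weights, and suppose that $B'=\gr_uB$ is finitely generated. The torus $\mathbb T\times\mathbb G_m$ acts on $B'$. An open subset of $\Spec B'$ is the weighted normal bundle of $\{y_1=\dots=y_k=0\}$ near $q$. Let $N_q\cong\CC^k$ be its fiber over $q$.

Let $\Delta$ be an effective $\mathbb Q$-divisor with initial divisor $\Delta'$. Inversion of adjunction on the weighted blow up, regarded as an orbifold, gives the following.
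\begin{itemize}
\item[$(\ast)$] If $\lambda u(\Delta)\leqslant A(u)$ and $\lambda\Delta'$ is log canonical at $q'\in N_q\setminus\{0\}$, then $A(v)\geqslant\lambda v(\Delta)$ for every $v$ whose center on the blow up contains the image of $q'$.
\end{itemize}

\begin{lemma}[{cf.~\cite[Theorem 3.2]{AZ}}]\label{lem:AZ}
The following assertions hold.
\begin{enumerate}
\item One has
$\lambda_q(B)\geqslant\min\big\{A(u)/S(u),\ \inf_{q'\in N_q\setminus\{0\}}\lambda_{q'}(B')\big\}$.
\item Let $g\in B$ be a prime eigenvector whose zero set contains $q$ and is smooth there, and let $0\leqslant c<1$. If the center of an invariant valuation $v$ contains $q$, then
$$
A(v)-c\,v(g)\geqslant\min\big\{(1-c)\deg g,\ \lambda_q(B/(g))\big\}\,S(v).
$$
\item If the orbit closure $D$ of $q$ is a divisor, then $\lambda_q(B)=1/S(\ord_D)\geqslant e(D)/e(B)$.
\end{enumerate}
\end{lemma}

\begin{proof}
To prove (1), fix $v$ and choose a basis of eigenvectors of $B_l$ adapted to both $u$ and $v$. Its divisor $\Delta$ satisfies $u(\Delta)\to S(u)$ and $v(\Delta)\to S(v)$. The divisor $\Delta'$ is an invariant basis type divisor of $B'$. It remains to apply the uniform bound for basis type divisors, and then $(\ast)$.

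For (2), choose the basis adapted to $\ord_g$ and $v$. Then $\Delta=(\frac1{\deg g}+o(1))\{g=0\}+\Delta_1$. The restriction of $\Delta_1$ to $\{g=0\}$ is asymptotically a convex combination of basis type divisors of $B/(g)$. So (2) follows from inversion of adjunction.

In (3), the only valuation to consider is $\ord_D$. Let $V(s)$ be the volume of $\mathcal O(1)-s\,\ord_D$ on $\operatorname{Proj}B$, divided by its value at $s=0$, and let $N=\dim B-1$. Then $V^{1/N}$ is concave on its support, and its derivative at $0$ is $-e(D)/e(B)$ by \cite{BFJ}. Hence $S(\ord_D)=(N+1)\int_0^\infty V(s)ds\leqslant e(B)/e(D)$.
\end{proof}

\section{Additive group actions on optimal degenerations}\label{sec:main}

Throughout this section, we suppose that $\mu<a_0$ and that $X$ is \emph{not} K-stable.

\subsection{The ambient pair}
Fix a rational number $\varepsilon>0$ that is sufficiently small in terms of $d,a_0,\dots,a_n$. Set
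$$
c=1-\frac{\mu}{d}-\varepsilon,\qquad \lambda=\inf_u\frac{A(u)-c\,u(f)}{S(u)},
$$
where $u$ runs over the divisorial valuations on $\PP$.

\begin{lemma}\label{lem:lambda}
One has $\lambda<\mu+d\varepsilon$.
\end{lemma}

\begin{proof}
By Theorem~\ref{thm:LXZ}, there is a prime divisor $E$ over $X$ such that $A(E)\leqslant\mu S(E)$ and $\gr_E(R/(f))$ is finitely generated. Lift homogeneous generators of this ring to $g_1,\dots,g_k\in R$.

Choose a model of $\PP$ on which, at its generic point, $E$ is the transversal intersection of the strict transform of $X$ with an exceptional divisor. Let $u$ be the monomial valuation that has a large integer weight on the first divisor and weight $1$ on the second. Then $u(g_j)=\ord_E(g_j)$ for all $j$, and $A(u)=A(E)+u(f)$ by adjunction. The monomials in $f,g_1,\dots,g_k$ provide bases of the spaces $R_l$, which show that $S(u)\geqslant S(E)+u(f)/d$. Therefore
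$$
A(u)-c\,u(f)\leqslant\mu S(E)+(\mu+d\varepsilon)\frac{u(f)}{d}<(\mu+d\varepsilon)S(u).\qedhere
$$
\end{proof}

The pair $(\PP,cX)$ is log Fano, and its anticanonical class is $\mathcal O((n+1)\mu+d\varepsilon)$. By Lemma~\ref{lem:lambda}, its stability threshold is
$$
\frac{(n+1)\lambda}{(n+1)\mu+d\varepsilon}<\frac{n+1}{n}.
$$
So $\lambda$ is computed by a divisorial valuation $v$ such that $\bar R=\gr_vR$ is finitely generated. We scale $v$ so that it takes integer values on $R$.

Set $\theta=(n+1)(\mu-\lambda)+d\varepsilon$. Every homogeneous Abhyankar valuation $u$ on $R$ satisfies
\begin{equation}\label{eq:min}
A(u)\geqslant c\,u(f)+\lambda S(u)+\theta\,m(u),
\end{equation}
with equality for $u=v$. Indeed, if $m(u)=0$, this is \cite[Theorem C]{BJ}, and both sides change equally when we add a multiple of the degree to $u$. Lemma~\ref{lem:lambda} also gives
\begin{equation}\label{eq:numbers}
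\lambda<a_0,\qquad c+\frac{\lambda}{d}<1,\qquad \lambda+\theta>\mu-(n-1)d\varepsilon .
\end{equation}

Let $Z\subset\PP$ be the center of $v$, and let $\mathfrak p\subset R$ be its ideal. The ring $\bar R$ is bigraded by degree and by $v$-weight. Its part of weight zero is $R/\mathfrak p$. We write $\bar g$ for the initial form of $g\in R$.

\subsection{Valuations on the central fiber}
For a bihomogeneous Abhyankar valuation $u$ on $\bar R$, we set
$$
A(u)=A(\bar\Omega;u),\qquad m(u)=\min\Big\{\frac{u(\bar x_k)}{a_k}\ \Big|\ x_k\notin\mathfrak p\Big\}.
$$

\begin{lemma}\label{lem:variation}
One has $A(u)\geqslant c\,u(\bar f)+\lambda S(u)+\theta\,m(u)$.
\end{lemma}

\begin{proof}
Choose $l$ such that $\bar R_l$ generates the $l$-th Veronese subring. Lift a bihomogeneous basis of $\bar R_l$ adapted to $u$ to a basis of $R_l$. Let $\mathcal G$ consist of this basis, of $f$, and of the coordinates.

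The lexicographic valuation $g\mapsto(v(g),u(\bar g))$ is Abhyankar and homogeneous. So it is the Gauss extension, with respect to a rational function $T$ of degree $1$, of a valuation that is monomial on a smooth model of $\PP$. We may assume that, at its center, the functions $g/T^{\deg g}$ for $g\in\mathcal G$ and the coefficient of $\Omega$ are monomials times units, up to a power of $T$. Replace every weight $(p_1,p_2)$ with $p_1+sp_2$ for a small $s>0$. We obtain a homogeneous Abhyankar valuation $v_s$ such that
$$
v_s(g)=v(g)+s\,u(\bar g)\ \text{ for } g\in\mathcal G,\qquad A(v_s)=A(v)+sA(u),\qquad m(v_s)=s\,m(u).
$$
Monomials in the chosen basis show that $S(v_s)\geqslant S(v)+sS(u_l)$, where $u_l$ is the filtration generated by $u|_{\bar R_l}$. Apply \eqref{eq:min} to $v_s$, subtract the equality for $v$, and divide by $s$. Then let $l\to\infty$.
\end{proof}

Let $\widetilde R$ be the normalization of $\bar R$.

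\begin{lemma}\label{lem:divisor}
For every prime divisor $D$ on $\Spec\widetilde R$, one has $A(\ord_D)\leqslant1$.
\end{lemma}

\begin{proof}
Let $\mathcal Y$ be the spectrum of the extended Rees algebra $\bigoplus_{p\in\mathbb Z}T^{-p}\{g\in R\mid v(g)\geqslant p\}$. It is normal, and $\{T=0\}=\Spec\bar R$. The form $T^{-A(v)}\Omega\wedge\dlog T$ has a simple pole along $\{T=0\}$, and it has no other zeros or poles. Its residue is $\pm\bar\Omega$. So the divisor of $\bar\Omega$ on $\Spec\widetilde R$ is minus the different, and the different is effective \cite[\S4.1]{Ko}.
\end{proof}

\subsection{Limits of the partial derivatives}
Let $\rho_i=-o(\partial_i;v)$. Then $\partial_i$ induces a non-zero derivation $\xi_i$ of $\bar R$ that lowers the degree by $a_i$ and the weight by $\rho_i$. The $\xi_i$ commute, and they extend to $\widetilde R$ by \cite{Se}. They are locally nilpotent because they lower the degree.

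They also preserve $\bar\Omega$. Indeed, write $\Omega=g\,\dlog y_0\wedge\dots\wedge\dlog y_n$ in a $v$-basis. The invariance of $\Omega$ under $\partial_i$ reads
$$
\sum_j y_j\frac{\partial}{\partial y_j}\Big(g\,\frac{\partial_iy_j}{y_j}\Big)=0,
$$
and the part of weight $v(g)-\rho_i$ of this identity is the invariance of $\bar\Omega$ under $\xi_i$. Finally, if $\rho_i>0$, then $\xi_i$ kills $R/\mathfrak p$.

Let $M$ be a set of indices such that $\rho_i>0$ for $i\in M$, and such that these $\xi_i$ are linearly independent over the fraction field of $\bar R$. For $g\in\bar R$, let $\deg_M(g)$ be the largest length of a product of these derivations that does not kill $g$. Set $b_M=-S(-\deg_M)$.

\begin{lemma}\label{lem:first}
One has $|M|\leqslant c\deg_M(\bar f)+\lambda b_M$ and $b_M\leqslant\sum_{i\in M}1/a_i$.
\end{lemma}

\begin{proof}
Let $L$ be the field of invariants. Then $\bar R\subset L[z_i\mid i\in M]$ with $\xi_i=\partial/\partial z_i$, and $\deg_M$ is the total degree in the $z_i$. The form $\bar\Omega$ is the product of $\bigwedge dz_i$ and a top form on $L$. So $u=-\deg_M$ is a bihomogeneous Abhyankar valuation with $A(u)=-|M|$ and $m(u)=0$. The first inequality is now Lemma~\ref{lem:variation}.

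If $g\in R$ has degree at most $j$ in the variables $x_i$ with $i\in M$, then $\deg_M(\bar g)\leqslant j$. Averaging over the monomials in $R_l$ gives the second inequality.
\end{proof}

Let
$$
J=\big\{i\ \big|\ \partial_if\notin\mathfrak p\big\}.
$$
We call two derivations \emph{proportional} if they are proportional over the fraction field of $\bar R$.

\begin{corollary}\label{cor:J}
The following assertions hold.
\begin{enumerate}
\item If $\rho_i>0$, then $\rho_i=v(f)-v(\partial_if)$.
\item One has $Z\subset X$, and $\rho_i=v(f)>0$ for all $i\in J$.
\item If $i,j\in J$ and $\xi_i,\xi_j$ are not proportional, then $\mu\big(\frac1{a_i}+\frac1{a_j}-\frac1d\big)\geqslant1$.
\item For every point $P\in Z$, one has $\lambda_P(X)<\mu+d\varepsilon$.
\end{enumerate}
\end{corollary}

\begin{proof}
If $\rho_i>0$ and $\xi_i\bar f=0$, then Lemma~\ref{lem:first} gives $1\leqslant\lambda/a_i$, which contradicts \eqref{eq:numbers}. This proves (1).

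Some polynomial has positive value, and repeated differentiation turns it into a non-zero constant. So $\rho_i>0$ for some $i$. Then $v(f)>0$ by (1), that is, $Z\subset X$. For $i\in J$ we have $\rho_i\geqslant v(f)$, so (2) follows from (1).

In (3), we have $\deg_{\{i,j\}}(\bar f)=1$, because $\xi_i\bar f$ and $\xi_j\bar f$ have weight zero. Hence $2\leqslant c+\lambda(\frac1{a_i}+\frac1{a_j})$. Since $\varepsilon$ is small, this implies (3).

Assertion (4) follows from Lemma~\ref{lem:AZ}(2) with $g=f$, because $\lambda<(1-c)d=\mu+d\varepsilon$.
\end{proof}

The next result is the main step.

\begin{proposition}\label{prop:heavy}
Let $J'\subset J$. Suppose that the $\xi_i$ with $i\in J'$ are pairwise proportional, and that the $\partial_if$ with $i\in J'$ have no common zero on $Z$. Then $Z$ contains a heavy point.
\end{proposition}

\begin{proof}
For $i\in J'$, let $h_i=\xi_i\bar f\in R/\mathfrak p$. The rational derivation $\eta=\xi_i/h_i$ satisfies $\eta\bar f=1$, so it does not depend on $i$. It lowers the degree by $d$, and $\eta^j=\xi_i^j/h_i^j$. So the function $\deg_{\{i\}}$ and the number $b=b_{\{i\}}$ do not depend on $i\in J'$ either.

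Let $W\subset\Spec\widetilde R$ be the common zero set of the coordinates that are not in $\mathfrak p$. By assumption, $\eta$ is regular outside $W$. Let $D$ be a divisorial component of $W$. It is invariant under the two gradings and under the $\xi_i$ with $i\in J'$. Hence $o(\xi_i;\ord_D)$ is a non-negative integer. Set
$$
m_D=m(\ord_D)>0,\qquad p_D=-o(\eta;\ord_D)=\ord_D(h_i)-o(\xi_i;\ord_D).
$$
The valuation $\ord_D-m_D\deg$ on $R/\mathfrak p$ has a non-empty center on $Z$. Let $P$ be a general point of this center. If $x_k(P)\ne0$, then $m_Da_k=\ord_D(\bar x_k)$ is an integer. Therefore
\begin{equation}\label{eq:mD}
m_D\geqslant\frac1{r_P}\geqslant\frac1{a_n}.
\end{equation}
Choose $i\in J'$ with $\partial_if(P)\neq0$, and put $o_D=o(\xi_i;\ord_D)$. Then
\begin{equation}\label{eq:pD}
\ord_D(h_i)=(d-a_i)m_D,\qquad p_D=(d-a_i)m_D-o_D.
\end{equation}

Let $\kappa$ be the maximum of $0$ and of all the ratios $p_D/m_D$. Then $\kappa<d$ by \eqref{eq:pD}. We claim that
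\begin{equation}\label{eq:b}
b\leqslant\frac1{d-\kappa}.
\end{equation}
Indeed, fix $x_k\notin\mathfrak p$. By normality, the operator $\bar x_k^{\lceil\kappa j/a_k\rceil}\eta^j$ maps $\bar R_l$ into a graded piece of $\widetilde R$ of degree at most $l-(d-\kappa)j+a_k$. Its kernel is $\{\deg_{\{i\}}<j\}$. The sum of $\deg_{\{i\}}$ over an adapted basis is the sum over $j\geqslant 1$ of the codimensions of these kernels. Since $\dim\widetilde R_l\sim\dim\bar R_l$, this sum is at most
$$
(1+o(1))\,\frac{l\dim\bar R_l}{(n+1)(d-\kappa)},
$$
which proves \eqref{eq:b}.

If $\kappa=0$, then Lemma~\ref{lem:first} gives $1\leqslant c+\lambda/d$, contrary to \eqref{eq:numbers}. Hence $\kappa>0$. Choose $D$ with $p_D=\kappa m_D$, and choose $P$ and $i$ as above. Then $p_D$ is a positive integer, and
$$
d-\kappa=a_i+\frac{o_D}{m_D}.
$$
Apply Lemma~\ref{lem:stretch} to $\ord_D$ and $\xi_i$, with $r=\ord_D(h_i)$. We get a bihomogeneous valuation $u$. By Lemma~\ref{lem:divisor} and the definition of $u$, we have
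$$
A(u)\leqslant1-p_D,\qquad u(\bar f)=0,\qquad m(u)=m_D,\qquad u\geqslant\ord_D-p_D\deg_{\{i\}}.
$$
Using bases adapted to both $\ord_D$ and $\deg_{\{i\}}$, we get $S(u)\geqslant S(\ord_D)-p_Db\geqslant m_D-p_Db$. Now Lemma~\ref{lem:variation} and \eqref{eq:b} give
\begin{equation}\label{eq:key}
1-(\lambda+\theta)m_D\ \geqslant\ p_D\Big(1-\frac{\lambda}{a_i+o_D/m_D}\Big).
\end{equation}

Suppose that $o_D\geqslant1$. Since $p_D\geqslant1$ and the bracket is positive, \eqref{eq:key} and \eqref{eq:mD} imply
$$
\lambda+\theta\leqslant\frac{\lambda}{1+a_im_D}\leqslant\frac{\mu+d\varepsilon}{1+a_0/a_n}.
$$
This contradicts \eqref{eq:numbers} for small $\varepsilon$. So $o_D=0$. Dividing \eqref{eq:key} by $m_D$, we obtain
$$
r_P-(\lambda+\theta)\geqslant(d-a_i)\Big(1-\frac{\lambda}{a_i}\Big).
$$
Here $\lambda<\mu+d\varepsilon$ and $\lambda+\theta>\mu-(n-1)d\varepsilon$. There are finitely many possible pairs $(r_P,a_i)$, and $\varepsilon$ is small. Thus $P$ is heavy.
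\end{proof}

By quasi-smoothness, the $\partial_if$ with $i\in J$ have no common zero on $Z$. So we get the following.

\begin{corollary}\label{cor:heavy}
If the $\xi_i$ with $i\in J$ are pairwise proportional, then $Z$ contains a heavy point.
\end{corollary}

Corollaries~\ref{cor:J}(3) and \ref{cor:heavy} prove the Criterion. For 3-folds, we need one more observation.

\begin{lemma}\label{lem:two}
Suppose that $a_0=1$, that $J=\{0,1\}$, and that $\xi_0,\xi_1$ are not proportional. Then $x_0=x_1=0$ on $Z$.
\end{lemma}

\begin{proof}
On the cone over $Z$, we have
$$
\partial_0f\,dx_0+\partial_1f\,dx_1=0,\qquad x_0\partial_0f+a_1x_1\partial_1f=0.
$$
If $x_0=0$ on $Z$, then $x_1=0$ as well. Otherwise these equations show that $x_1/x_0^{a_1}$ is a constant $s$ on $Z$. Then $\partial=\partial_0+sa_1x_0^{a_1-1}\partial_1$ satisfies $\partial f\in\mathfrak p$. It also satisfies $o(\partial;v)=-v(f)$, because $\xi_0$ and $\xi_1$ are not proportional. But $\partial$ is a partial derivative in the coordinates $x_0,\,x_1-sx_0^{a_1},\,x_2,\dots,x_n$. This contradicts Corollary~\ref{cor:J}(1).
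\end{proof}

\section{K-stability of Fano 3-fold hypersurfaces}

Now let $n=4$, and let $X$ be terminal. We denote the coordinates by $x,y,z,t,w$ and the coordinate points by $P_x,\dots,P_w$. We identify $J$ with a set of coordinates.

By the list in \cite{ACP}, there are $103$ families with $I\leqslant2$ and $20$ families with $I\geqslant4a_0$. The equality $I=4a_0$ occurs only for $a_0=1$. The remaining eight families are as follows.
$$
\begin{array}{clc@{\qquad\qquad}clc}
\toprule
\text{Family}&X&\mu&\text{Family}&X&\mu\\
\midrule
104&X_2\subset\PP^4&3/4&108&X_{12}\subset\PP(1,2,3,4,5)&3/4\\
105&X_3\subset\PP(1,1,1,1,2)&3/4&109&X_{15}\subset\PP(1,2,3,5,7)&3/4\\
106&X_4\subset\PP(1,1,1,2,2)&3/4&110&X_{21}\subset\PP(1,3,5,7,8)&3/4\\
107&X_6\subset\PP(1,1,2,2,3)&3/4&122&X_{14}\subset\PP(2,3,4,5,7)&7/4\\
\bottomrule
\end{array}
$$
In Family 122, quasi-smoothness allows us to write
\begin{equation}\label{eq:122}
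f=w^2+zt^2+\alpha y^3t+\beta y^2z^2+xf_{12}(x,y,z,t),
\end{equation}
where $f_{12}$ contains $z^3$, and contains $y^4$ if $\alpha=0$. Moreover, $(\alpha,\beta)\neq(0,0)$. Otherwise $X$ would fail to be quasi-smooth at a zero of $f_{12}$ on the curve $\{x=t=w=0\}$.

\subsection{Hypersurfaces that are not K-stable}

\begin{lemma}[{cf.~\cite{GMSY}}]\label{lem:Lich}
If $I\geqslant4a_0$, then $X$ is not K-polystable.
\end{lemma}

\begin{proof}
The ring $R/(f)$ is factorial, so $x$ is prime in it. Lemma~\ref{lem:monomial} gives $\beta_X(\ord_x)=1-\mu/a_0\leqslant0$. If $X$ is K-polystable, then equality holds, and $X$ is isomorphic to the central fiber $\{f(0,y,z,t,w)=0\}$. In this case $a_0=1$, so $P_x$ is a singular Gorenstein point of the central fiber. But the singular points of $X$ are terminal quotient singularities, which are not Gorenstein.
\end{proof}

\begin{lemma}\label{lem:unstable}
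The two exceptions in Main Theorem are K-unstable.
\end{lemma}

\begin{proof}
In Family 105, we can write $f=wx+f_3(y,z,t)$. The weights $(1,0,0,0,-1)$ give $\beta_X=\frac14-\frac58<0$ by Lemma~\ref{lem:monomial}.

Now let $X$ be given by \eqref{eq:109} with $\alpha=0$. If $\gamma=0$, take the weights $(4,0,1,0,-2)$. If $\beta=0$, take the weights $(8,1,0,0,-4)$. In both cases $u_f=0$, and $f_u-w^2x$ is free of $x$ and contains $t^3$. So $f_u$ is irreducible. We get, respectively,
$$
\beta_X=1+\frac34-\frac{25}{14}=-\frac1{28},\qquad \beta_X=2+\frac58-\frac{25}{7}=-\frac{53}{56}.\qedhere
$$
\end{proof}

\begin{lemma}\label{lem:106}
The members of Families 104 and 106 are K-polystable, but not K-stable.
\end{lemma}

\begin{proof}
This is well known for the quadric. In Family 106, we can write $f=t^2+w^2+f_4(x,y,z)$, where $f_4$ defines a smooth curve. So $\mathrm{Aut}(X)$ is infinite, and $X$ is not K-stable.

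The quotient of $X$ by the sign changes of $t$ and $w$ is $\PP(1,1,1,4)$, with coordinates $x,y,z$ and $s=t^2$. Its orbifold boundary is $\frac12(D_1+D_2)$, where $D_1=\{s=0\}$ and $D_2=\{s+f_4=0\}$. Each pair $(\PP(1,1,1,4),\frac34D_i)$ is a quotient of $\PP^3$, and the pair with boundary $D_1+D_2$ is log canonical. So every divisorial valuation $u$ satisfies
$$
A(u)\geqslant S(u)+\tfrac38u(D_1+D_2),\qquad A(u)\geqslant u(D_1+D_2).
$$
Adding these with coefficients $\frac34$ and $\frac7{32}$, we get $\frac{31}{32}A(u)\geqslant\frac34S(u)+\frac12u(D_1+D_2)$. Hence the quotient pair is K-stable, and $X$ is K-polystable by \cite[Theorem 1.2]{LZ}.
\end{proof}

\subsection{Estimates at special points}

\begin{proposition}\label{prop:local}
If $X$ is given by \eqref{eq:109} with $\alpha=0$ and $\beta\gamma\neq0$, then $\lambda_{P_w}(X)\geqslant\frac{23}{30}$. If $X$ is given by \eqref{eq:122}, then $\lambda_{P_z}(X)\geqslant\frac{105}{59}$, and $\lambda_{P_y}(X)\geqslant\frac{50}{27}$ when $\alpha=0$.
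\end{proposition}

\begin{proof}
In each case, the coordinate $x$ can be eliminated at the given point $P$. We apply Lemma~\ref{lem:AZ}(1) to the following valuation $u$, which is monomial in the other three coordinates that vanish at $P$. We scale the variables so that $f_u$ has unit coefficients. The last column comes from Lemma~\ref{lem:monomial}.
$$
\begin{array}{cllllc}
\toprule
&\text{Family}&P&\text{weights}&f_u&A(u)/S(u)\\
\midrule
\text{(a)}&109&P_w&(24,6,9,8,0)&w^2x+wy(z^2+y^3)+t^3&23/30\\
\text{(b)}&122,\ \beta\ne0&P_z&(2,1,0,1,1)&z^3x+w^2+zt^2+y^2z^2&45/23\\
\text{(c)}&122,\ \beta=0&P_z&(6,1,0,3,3)&z^3x+w^2+zt^2+y^3t&105/59\\
\text{(d)}&122,\ \alpha=0&P_y&(4,0,2,1,2)&y^4x+w^2+zt^2+y^2z^2&50/27\\
\bottomrule
\end{array}
$$
Let $B'=R/(f_u)$, and let $x_P$ be the non-zero coordinate of $P$. We must bound $\lambda_{q'}(B')$ at the points $q'$ that have $x_P=1$ and some other non-zero coordinate.

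We cut by the element $g$ given in the next table, with $s\in\CC^*$ chosen so that $g(q')=0$. In the chart $x_P\neq0$, the divisor $\{g=0\}$ is integral and is smooth at $q'$. The set $\{f_u=g=x_P=0\}$ has dimension $2$. So the complete intersection $B'/(g)$ is a domain, of multiplicity $d\deg g/(a_0\cdots a_4)$.

The orbit closure $D$ of $q'$ under the two-dimensional torus is a divisor in $\Spec B'/(g)$. Its multiplicity is computed as follows. Let $\chi_i=(a_i,u_i)$, and let $x_j$ be a non-zero coordinate of $q'$ with the largest ratio $u_j/a_j$. Then $D$ is finite over $\Spec\CC[x_P,x_j]$. The degree of this map is the index $\nu$ of $\langle\chi_P,\chi_j\rangle$ in the lattice spanned by the characters of all non-zero coordinates of $q'$. So $e(D)=\nu/(a_Pa_j)$.
$$
\begin{array}{cllcc}
\toprule
&q'&g&e(B'/(g))&e(D)\geqslant\\
\midrule
\text{(a)}&x=0,\ y\ne0&x&1/14&1/14\\
&x\ne0,\ y=0&y&1/7&1/7\\
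&xy\ne0,\ z=0&z&3/14&4/7\\
&xyz\ne0&z^2-sy^3&3/7&8/7\\
\midrule
\text{(b)}&x=0,\ y\ne0&x&1/30&1/12\\
&x=y=0&x&1/30&1/10\\
&x\ne0,\ y=0&y&1/20&1/4\\
&xy\ne0,\ t=0&t&1/12&1/4\\
&xyt\ne0&t^2-sy^2z&1/6&1/2\\
\midrule
\text{(c)}&x=t=0&x&1/30&1/12\\
&x=0,\ t\ne0&x&1/30&1/10\\
&x\ne0,\ y=0&y&1/20&1/4\\
&xy\ne0,\ t=0&t&1/12&3/4\\
&xyt\ne0&y^3-szt&3/20&3/4\\
\midrule
\text{(d)}&x=z=0&x&1/30&1/15\\
&x=0,\ z\ne0&x&1/30&1/12\\
&x\ne0,\ z=0&z&1/15&1/3\\
&xz\ne0,\ t=0&t&1/12&1/3\\
&xzt\ne0&t^2-sy^2z&1/6&2/3\\
\bottomrule
\end{array}
$$
By Lemma~\ref{lem:AZ}(2) and (3), we get $\lambda_{q'}(B')\geqslant1$ in case (a), and $\lambda_{q'}(B')\geqslant2$ in the other cases.

The only points missing from the table are those with $x=y=t=0$ and $z\ne0$ in case (a). There we apply Lemma~\ref{lem:AZ}(1) again, with weight $3$ on $y$ and weight $1$ on $t$. Then $x$ has weight $3$, we have $A/S=\frac89$, and the graded ring is
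$$
B''=R/(w^2x+wyz^2+t^3),\qquad e(B'')=\tfrac1{14}.
$$
The torus now has dimension $3$, and the orbit closures of the points with $zw\ne0$ and $(y,t)\ne(0,0)$ are the divisors
$$
\{x=0\},\qquad\{y=0\},\qquad\{t=wx+yz^2=0\},\qquad\{wx=syz^2,\ t^3=-(1+s)wyz^2\},
$$
where $s\neq0,-1$. Their ratios $e(D)/e(B'')$ are $1$, $2$, $\frac83$ and $8$. So $\lambda_{q'}(B')\geqslant\frac89>\frac{23}{30}$.
\end{proof}

\begin{proposition}\label{prop:alpha}
If $X$ is given by \eqref{eq:109} with $\alpha\ne0$, then $\lambda_{P_w}(X)\geqslant\frac{45}{59}$.
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:AZ}(2) with $g=y$, it suffices to prove the same bound for $B=R/(f,y)$. After scaling, its equation is
$$
w^2x+wzt+t^3+z^5+xf_{14}(x,z,t)=0.
$$
The functions $z$ and $t$ are local coordinates on the slice $w=1$. Let $v$ be an invariant divisorial valuation. We may assume that it is centered at the origin of the slice, because such valuations compute log canonical thresholds in the limit. Set
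$$
(\zeta,\sigma,k)=\begin{cases}(t,z,3)&\text{if } v(z)/v(t)\geqslant\frac23,\\ (z,t,5)&\text{otherwise.}\end{cases}
$$
In both cases $\deg\sigma=k$. Let $u$ be the monomial valuation with $u(\zeta)=1$ and $u(\sigma)=k-1$. Its graded ring $B'$ is given by $w^2x+w\zeta\sigma+\zeta^k=0$. We have $A(u)=k$ and $S(u)=k+\frac{k-1}{k}$, so $A(u)/S(u)\geqslant\frac9{11}$.

First we compute the $S$-invariants of the invariant divisors of $B'$ that meet the chart $w\ne0$. The function $h=\zeta^{k-1}/w$ has degree $k$. It is integral over $B'$, since $h^2+\sigma h+\zeta^{k-2}x=0$. Put $\sigma'=\sigma+h$. Then $x=-\zeta\sigma'/w$, so $B'[h]$ is generated by Laurent monomials in $w,\zeta,\sigma'$. Its cone of exponents is the union of the simplicial cones spanned by $\sigma',h,x$ and by $\sigma',h,w$. Their parts of degree at most $1$ have volumes in the ratio $7(k-2):(k-1)$. Taking barycenters, we get
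$$
Q:=S(\ord_\zeta)=\frac{k-1}{k}+\frac{7(k-2)}{8k-15},\qquad Q':=S(\ord_{\sigma'})=\frac1k+\frac{7(k-2)}{8k-15}.
$$
So $(Q,Q')=(\frac{13}9,\frac{10}9)$ for $k=3$, and $(Q,Q')=(\frac{41}{25},\frac{26}{25})$ for $k=5$. Note that $Q+(k-1)Q'=S(u)$.

The other divisors are $D_s=\{\sigma+sh=0\}$ with $s\ne1$. We have $S(\ord_{D_0})=\frac1k$. If $s\ne0,1$, then $D_s$ is finite over $\Spec\CC[x,w]$, so $e(D_s)\geqslant\frac17=e(B')$ and $S(\ord_{D_s})\leqslant1$.

Let $\Delta$ be a basis type divisor adapted to $u$ and $v$. We omit terms that tend to $0$ as $l\to\infty$. On the slice, the initial divisor of $\Delta$ is given by
$$
\zeta^{p}\prod_s\big(\sigma+s\zeta^{k-1}\big)^{p_s},\qquad p\leqslant Q,\quad p_s\leqslant\tfrac{10}9 .
$$
If $v(\sigma)\geqslant(k-1)v(\zeta)$, then the center of $v$ on the weighted blow up is not contained in the strict transform of $\{\zeta=0\}$. So $A(v)\geqslant\frac9{11}S(v)$ by $(\ast)$.

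Otherwise, write $v(\sigma)/v(\zeta)=b/a<k-1$ with coprime positive integers $a$ and $b$. Let $u_1$ be the monomial valuation with $u_1(\zeta)=a$ and $u_1(\sigma)=b$. The Newton polygon of $\Delta$ has the vertex $\zeta^p\sigma^{p'}$, where $p'=\sum p_s$ and $p+(k-1)p'=S(u)$. Since $p\leqslant Q$ and $b<(k-1)a$, we get
$$
u_1(\Delta)\leqslant ap+bp'\leqslant aQ+bQ'\leqslant\tfrac{59}{45}(a+b)=\tfrac{59}{45}A(u_1).
$$
The last inequality holds because $b/a\geqslant\frac23$ if $k=3$, and $b/a>\frac32$ if $k=5$.

The monomials of least $u_1$-weight have exponent at most $p$ in $\zeta$. So every factor $\sigma^a-s\zeta^b$ with $s\neq0$ occurs in the $u_1$-initial divisor with multiplicity at most $Q/b$. This is less than $1$ if $b\geqslant2$. If $b=1$, then $a=1$. In that case the stabilizer of $P_w$ permutes these factors in orbits of length $7$, so the multiplicity is at most $Q/7<1$.

The center of $v$ on the blow up defined by $u_1$ is not contained in the strict transforms of the two axes. Hence $(\ast)$ gives $A(v)\geqslant\frac{45}{59}S(v)$.
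\end{proof}

\subsection{The proof}
By Lemmas~\ref{lem:Lich}, \ref{lem:unstable} and \ref{lem:106}, we may assume that $I\leqslant2$, or that $X$ belongs to one of Families 107, 108, 109, 110 and 122. In Family 109, we may assume that $\alpha\ne0$ or $\beta\gamma\neq0$. We must show that $X$ is K-stable.

\begin{lemma}\label{lem:list}
The only possible heavy points are $P_w$ in Family 109 and $P_z$ in Family 122.
\end{lemma}

\begin{proof}
Let $P$ be heavy, with $i$ as in the definition. Then $d-a_i=kr_P$ for a positive integer $k$, and $k(1-\mu/a_i)\leqslant1-\mu/r_P<1$.

Suppose that $k=1$. Then $f$ contains $x_ix_j$ for a non-zero coordinate $x_j$ of $P$ of weight $r_P$. If $j=i$, then $d=2r_P$, and $P$ has a second non-zero coordinate because $P\in X$. This coordinate also has weight $r_P$. So in any case $d$ is the sum of the weights of two different coordinates. Then $I$ is the sum of the other three weights, which is false in all our families.

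Hence $k\geqslant2$, so $a_i<2\mu$. This excludes $I\leqslant2$. In Families 107--110, it gives $a_i=1$. Then $r_P$ divides $d-1$, and $r_P\geqslant\frac{d+2}4$. This happens only for $r_P=7$ in Family 109. In Family 122, we have $r_P>\frac74$ and $a_i\in\{2,3\}$. Since $r_P$ does not divide $11$, we get $a_i=2$. Then $r_P$ divides $12$ and $r_P\geqslant\frac{13}4$, so $r_P=4$.
\end{proof}

Suppose that $X$ is not K-stable, and use the notation of Section~\ref{sec:main}. We have
$$
\tfrac{23}{30}>\tfrac{45}{59}>\tfrac34,\qquad \tfrac{50}{27}>\tfrac{105}{59}>\tfrac74.
$$
So, by Corollary~\ref{cor:J}(4), the center $Z$ contains none of the points considered in Propositions~\ref{prop:local} and \ref{prop:alpha}. In particular, $Z$ has no heavy points. By Corollary~\ref{cor:heavy}, the $\xi_i$ with $i\in J$ are not all proportional. Then, for every $i\in J$, there is $j\in J$ such that $\xi_i$ and $\xi_j$ are not proportional. By Corollary~\ref{cor:J}(3), such a pair satisfies
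\begin{equation}\label{eq:pair}
\mu\Big(\frac1{a_i}+\frac1{a_j}-\frac1d\Big)\geqslant1.
\end{equation}
This is impossible if $I\leqslant2$. It is also impossible in Family 110, where the left hand side is at most $\frac{27}{28}$. Four families remain.

\smallskip
\emph{Families 108 and 109.} Here \eqref{eq:pair} forces $J=\{x,y\}$. By Lemma~\ref{lem:two}, we have $x=y=0$ on $Z$. So $Z$ lies in the singular locus of the polynomial $f(0,0,z,t,w)$. Up to scaling, this polynomial is $z^4+t^3+sztw$ or $z^5+t^3+sztw$ for some $s\in\CC$. Hence $Z=P_w$. But $a_4$ cannot divide both $d-1$ and $d-2$, so $\partial_xf$ or $\partial_yf$ vanishes at $P_w$. This contradicts $J=\{x,y\}$.

\smallskip
\emph{Family 107.} Write $f=w^2+f_6(x,y,z,t)$. By \eqref{eq:pair}, the set $J$ contains $x$ or $y$, and it does not contain $w$. So $w=0$ on $Z$. The derivatives $\partial_xf$ and $\partial_yf$ have odd degree, so $(x,y)\ne(0,0)$ at a general point $P\in Z$. By Lemma~\ref{lem:two}, the set $J$ contains $z$ or $t$.

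After a change of coordinates, we have $P=P_x$, and $f$ contains $x^4z$ or $x^4t$. Cut the cone first by $y$, and then by a general linear form in $z$ and $t$. Both sections are integral and are smooth over $P$. The second one has multiplicity $1$, as does the orbit over $P$. So Lemma~\ref{lem:AZ}(2) and (3) give $\lambda_P(X)\geqslant1$. This contradicts Corollary~\ref{cor:J}(4).

\smallskip
\emph{Family 122.} Let $J'=J\setminus\{x\}$. For two elements of $J'$, the left hand side of \eqref{eq:pair} is at most $\frac{43}{48}$. So the $\xi_i$ with $i\in J'$ are pairwise proportional.

By Euler's identity and quasi-smoothness, a common zero on $X$ of $\partial_yf$, $\partial_zf$, $\partial_tf$ and $\partial_wf$ satisfies $x=0$. It is then a singular point of the polynomial $w^2+zt^2+\alpha y^3t+\beta y^2z^2$. Since $(\alpha,\beta)\ne(0,0)$, the only such points are $P_z$ and, when $\alpha=0$, the point $P_y$. We have seen that they do not lie in $Z$. Hence the $\partial_if$ with $i\in J'$ have no common zero on $Z$. By Proposition~\ref{prop:heavy}, the center $Z$ contains a heavy point, which is again a contradiction.

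\smallskip
Thus $X$ is K-stable in every case, and Main Theorem is proved.

\begin{thebibliography}{99}

\bibitem{AZ} H.~Abban, Z.~Zhuang, \emph{K-stability of Fano varieties via admissible flags}, Forum Math. Pi \textbf{10} (2022), e15.

\bibitem{AZ2} H.~Abban, Z.~Zhuang, \emph{Seshadri constants and K-stability of Fano manifolds}, Duke Math. J. \textbf{172} (2023), 1109--1144.

\bibitem{ACP} H.~Ahmadinezhad, I.~Cheltsov, J.~Park, \emph{On geometry of Fano threefold hypersurfaces}, in: Rationality of Varieties, Progr. Math. \textbf{342}, Birkh\"auser, 2021.

\bibitem{BJ} H.~Blum, M.~Jonsson, \emph{Thresholds, valuations, and K-stability}, Adv. Math. \textbf{365} (2020), 107062.

\bibitem{BLZ} H.~Blum, Y.~Liu, C.~Zhou, \emph{Optimal destabilization of K-unstable Fano varieties via stability thresholds}, Geom. Topol. \textbf{26} (2022), 2507--2564.

\bibitem{BFJ} S.~Boucksom, C.~Favre, M.~Jonsson, \emph{Differentiability of volumes of divisors and a problem of Teissier}, J. Algebraic Geom. \textbf{18} (2009), 279--308.

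\bibitem{BS} G.~Brown, K.~Suzuki, \emph{Fano 3-folds with divisible anticanonical class}, Manuscripta Math. \textbf{123} (2007), 37--51; \emph{Computing certain Fano 3-folds}, Japan J. Indust. Appl. Math. \textbf{24} (2007), 241--250.

\bibitem{CFST} L.~Campo, K.~Fujita, T.~Sano, L.~Tasin, \emph{K-stability of Fano weighted hypersurfaces via plt flags and convex geometry}, arXiv:2601.02974.

\bibitem{CO} L.~Campo, T.~Okada, \emph{K-stability of Fano threefold hypersurfaces of index 1}, arXiv:2409.09492.

\bibitem{Ch} I.~Cheltsov, \emph{Fano varieties with many selfmaps}, Adv. Math. \textbf{217} (2008), 97--124.

\bibitem{CCC} J.-J.~Chen, J.~A.~Chen, M.~Chen, \emph{On quasismooth weighted complete intersections}, J. Algebraic Geom. \textbf{20} (2011), 239--262.

\bibitem{De} R.~Dervan, \emph{On K-stability of finite covers}, Bull. Lond. Math. Soc. \textbf{48} (2016), 717--728.

\bibitem{Fu} K.~Fujita, \emph{A valuative criterion for uniform K-stability of $\mathbb Q$-Fano varieties}, J. Reine Angew. Math. \textbf{751} (2019), 309--338.

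\bibitem{GMSY} J.~Gauntlett, D.~Martelli, J.~Sparks, S.-T.~Yau, \emph{Obstructions to the existence of Sasaki--Einstein metrics}, Comm. Math. Phys. \textbf{273} (2007), 803--827.

\bibitem{IF} A.~R.~Iano-Fletcher, \emph{Working with weighted complete intersections}, in: Explicit Birational Geometry of 3-folds, Cambridge University Press, 2000, 101--173.

\bibitem{KML} S.~Kaliman, L.~Makar-Limanov, \emph{On the Russell--Koras contractible threefolds}, J. Algebraic Geom. \textbf{6} (1997), 247--268.

\bibitem{KOW} I.-K.~Kim, T.~Okada, J.~Won, \emph{K-stability of birationally superrigid Fano 3-fold weighted hypersurfaces}, arXiv:2011.07512.

\bibitem{KW} I.-K.~Kim, J.~Won, \emph{Unstable singular del Pezzo hypersurfaces with lower index}, Comm. Algebra \textbf{49} (2021), 2679--2688.

\bibitem{Ko} J.~Koll\'ar, \emph{Singularities of the minimal model program}, Cambridge University Press, 2013.

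\bibitem{Li} C.~Li, \emph{K-semistability is equivariant volume minimization}, Duke Math. J. \textbf{166} (2017), 3147--3218.

\bibitem{LWX} C.~Li, X.~Wang, C.~Xu, \emph{Algebraicity of the metric tangent cones and equivariant K-stability}, J. Amer. Math. Soc. \textbf{34} (2021), 1175--1214.

\bibitem{LiuXu} K.~Liu, H.~Xu, \emph{K\"ahler--Einstein metrics on quartic hypersurfaces}, arXiv:2611.38927.

\bibitem{LST} Y.~Liu, T.~Sano, L.~Tasin, \emph{Infinitely many families of Sasaki--Einstein metrics on spheres}, arXiv:2203.08468.

\bibitem{LX} Y.~Liu, C.~Xu, \emph{K-stability of cubic threefolds}, Duke Math. J. \textbf{168} (2019), 2029--2073.

\bibitem{LXZ} Y.~Liu, C.~Xu, Z.~Zhuang, \emph{Finite generation for valuations computing stability thresholds and applications to K-stability}, Ann. of Math. \textbf{196} (2022), 507--566.

\bibitem{LZ} Y.~Liu, Z.~Zhu, \emph{Equivariant K-stability under finite group action}, Internat. J. Math. \textbf{33} (2022), 2250007.

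\bibitem{ST1} T.~Sano, L.~Tasin, \emph{On K-stability of Fano weighted hypersurfaces}, arXiv:2111.15209.

\bibitem{ST2} T.~Sano, L.~Tasin, \emph{Delta invariants of weighted hypersurfaces}, arXiv:2408.03057.

\bibitem{Se} A.~Seidenberg, \emph{Derivations and integral closure}, Pacific J. Math. \textbf{16} (1966), 167--173.

\bibitem{Te} M.~Temkin, \emph{Metrization of differential pluriforms on Berkovich analytic spaces}, in: Nonarchimedean and Tropical Geometry, Springer, 2016, 195--285.

\bibitem{dP} \emph{Numerical classification and K-stability of weighted del Pezzo surfaces}, preprint, arXiv:2612.16086.

\end{thebibliography}
\end{document}
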